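\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{hyp}{Hypothesis $(\mathrm T_\ell)$}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\def\X{\mathcal{X}}
\def\e{\epsilon}
\def\w{\omega}
\def\p{\mathfrak{p}}
\def\val{\mathbf{v}}
\def\T{(\mathrm T_\ell)}
\def\reg{\operatorname{reg}}
\def\Res{\operatorname{Res}}
\def\Sel{\operatorname{Sel}}
\def\Nm{\operatorname{Nm}}

\begin{document}

\title{The Abel-Jacobi Map Outside the Critical Strip}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14C25, 14C30, 11R34, 19E15, 19F27}
\keywords{Abel-Jacobi map, regulator, higher Chow group, Selmer group}

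\begin{abstract}
We prove that on varieties of arbitrary dimension over $\Q$, combinations of Milnor symbols realize prescribed real regulators while having zero valuation at every prime. We deduce that the Tate conjecture for mixed motives implies Jannsen's vanishing conjecture for large twists and the weak Leopoldt conjecture, for all smooth projective varieties over number fields. In the same range it implies the Bloch--Kato rank formula, and Beilinson's rank conjecture for extensions of geometric origin.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

Let $X$ be a smooth projective variety of dimension $m$ over a number field $F$. Regard it as a $\Q$-scheme, and put $M=H^{2p-n-1}(X)(p)$. For $n\geq2$, a class in $CH^p(X,n)$ determines an extension of $\Q(0)$ by $M$ inside the cohomology of a pair of varieties \cite{Sch}, \cite[\S6]{KLM}. Write $E(M)$ for the group of all extensions of such geometric origin (see 2.1). It carries a real and an $\ell$-adic Abel-Jacobi map,
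\[
r_\infty:E(M)\otimes\R\to H_{\mathcal D}:=H^{2p-n}_{\mathcal D}(X_{/\R},\R(p)),\qquad
r_\ell:E(M)\otimes\Q_\ell\to H^1(\Q,M_\ell).
\]
Kerr, Lewis and M\"uller-Stach \cite{KLM} compute the Hodge class of the extension attached to a cycle. Their formula reduces to the periods of a single current \cite[5.7]{KLM} when
\begin{equation}\label{range}
n\geq p\quad\text{or}\quad p>m.
\end{equation}
We work in this range, with $n\ge2$, and ask which values the two maps take.

Beilinson \cite{Be} and Bloch and Kato \cite{BK} predict that the integral classes form a rational structure on $H_{\mathcal D}$ and on $H^1_f(\Q,M_\ell)$. This requires a supply of extensions, and also the vanishing of a Selmer group. Both are available for number fields, by Garland \cite{Ga1}, Borel \cite{Bo} and Soul\'e \cite{So}. In positive dimension the results in the literature rest on special structure, such as modular units or complex multiplication. See \cite{Be,De,Ka}, and \cite{ABH,BLN} for recent work. We show that for arbitrary $X$ both follow from an injectivity statement.

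\begin{hyp}
The map $r_\ell$ is injective for $M=H(1)$, for every effective mixed motive $H$ over $\Q$.
\end{hyp}

This is a formal consequence of the Tate conjecture for mixed motives, in the form that compares Galois invariants with Hodge classes (2.1). It does not assert the existence of any cycle or extension. Unlike the Fontaine--Mazur conjecture, it concerns only Galois representations already known to come from geometry.

\begin{thm}\label{main}
Assume $\T$. Let $n\geq2$ and suppose that \eqref{range} holds.

(a) $H^1_f(\Q,M_\ell^\vee(1))=0$, and $\dim H^1_f(\Q,M_\ell)=\dim H_{\mathcal D}$.

(b) The map $r_\infty$ is onto, and the image of $r_\ell$ contains $H^1_f(\Q,M_\ell)$. For every field embedding $\Q_\ell\subset\C$, the composite $r_\infty r_\ell^{-1}$ is an isomorphism $H^1_f(\Q,M_\ell)\otimes\C\simeq H_{\mathcal D}\otimes\C$.

(c) If $n>p$ or $p>m+1$, then $r_\infty$ and $r_\ell$ are both isomorphisms.
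\end{thm}

\begin{cor}\label{cor}
Assume $\T$. Let $G_S$ be the Galois group of the maximal extension of $F$ unramified outside a finite set $S$, which contains the bad places and those above $\ell\infty$.

(i) (Jannsen's conjecture \cite{Ja1}.) $H^2(G_S,H^i(X_{\bar F},\Q_\ell(p)))=0$ for all $p>i+1$.

(ii) (The weak Leopoldt conjecture \cite{PR}.) For every $i$, the Iwasawa cohomology $H^2$ of a lattice in $H^i(X_{\bar F},\Q_\ell)$ along $F(\mu_{\ell^\infty})/F$ is a torsion module.

(iii) In the range of Theorem \ref{main}, let $\Lambda\subset H_{\mathcal D}$ be the $\Q$-span of the regulators of those cycles in $CH^p(X,n)$ whose $\ell$-adic class lies in $H^1_f$. Then $\Lambda\otimes\R\to H_{\mathcal D}$ is injective. In case (c) all cycles are allowed.
\end{cor}

These statements are conditional, since $\T$ is open. We do not show that every element of $E(M)$ comes from a higher Chow cycle on $X$, and we prove nothing about $L$-values.

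The construction behind them, Theorem \ref{symbols}, does not use $\T$. It is an analogue of Dirichlet's unit theorem in every dimension $d$. Let $X/\Q$ be geometrically connected without real points, as can be arranged by a double cover. The theorem says in particular that \emph{every primitive class in $H^{d+1}_{\mathcal D}(X_{/\R},\R(d+1))$ is the regulator of a combination of symbols $\{f_0,\dots,f_d\}$ with valuation zero at every prime}. The symbols live on an affine open set on which the primitive cohomology survives. The proof uses the recent zero-free half-plane for Hecke $L$-functions \cite{OAI,CT,Liu}, quoted in 2.4.

The paper is arranged as follows. In \S3 we study the symbols attached to $d+1$ hypersurfaces, one place at a time. In \S5 we find many such tuples whose resultant has only small prime factors. They outnumber the local invariants, as the relations do in the number field sieve. A positivity argument (\S4), in the spirit of Garland's method \cite{Ga2}, shows that different places cannot compensate one another. This gives Theorem \ref{symbols} in \S6. In \S7 we induct on the weight: a nonzero Selmer class would lift to a class that is locally trivial too often for Chebotarev's theorem. Three technical ideas are borrowed. The pruning in \S4 follows a pattern from high-dimensional expanders \cite{EK}. The treatment of exceptional characters is Linnik's, as in \cite{DK}. Averaging over a form of high degree to gain independence is done in \cite{BST}.

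\section{\textbf{Some definitions}}

\subsection{Motives}
Fix a prime $\ell$ and embeddings $\bar\Q\subset\C$ and $\Q_\ell\subset\C$. A realization is a rational mixed Hodge structure $H_B$ with a continuous action of $G_\Q$ on $H_\ell=H_B\otimes\Q_\ell$. By a \emph{motive} we mean an object of the full subcategory generated by the groups $H^i(Y,Z)$ of pairs of $\Q$-varieties, under sums, tensor products, duals and subquotients (cf.\ \cite{Ja2}). We put $E(M)=\mathrm{Ext}^1(\Q(0),M)$ in this category. Global Galois cohomology classes are always taken to be unramified almost everywhere.

The Tate conjecture here reads $\mathrm{Hom}(\Q(0),V)\otimes\Q_\ell=V_\ell^{G_\Q}$ for all motives $V$. Applied to the extension of $\Q(0)^j$ by $M$ defined by $j$ independent elements of $E(M)$, it gives $\T$.

A motive is \emph{effective} if it is a subquotient of a sum of homology groups $H_i(Y,Z)$, with $Y$ projective and $Z$ closed. Effective motives have weights $\le0$, so $H\mapsto E(H(1))$ is left exact on them. Pure motives are polarizable and hence semisimple. A simple effective motive of weight $-d$ is a summand of $H_d(Y)$ for some smooth projective $Y$. By duality and hard Lefschetz, \eqref{range} implies $M=H(1)$ with $H$ effective of weight $1-n$. In case (c) of Theorem \ref{main}, $H(-1)$ is effective as well.

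\subsection{Local regulators}
Let $H$ be effective and put $N=H_\ell^\vee$. The Hodge class of $e\in E(H(1))$ lies in $H_\C/H_B(1)$. Its real part $r_\infty(e)$ lies in the subspace $H_\R^+$ fixed by complex conjugation. Put $H_\infty=H_\R^+\otimes\C$.

At a prime $q$, including $q=\ell$, we use Berkovich's description of weight zero \cite[Theorem 1.1 and its proof]{Ber2}. It rests on alterations, the weight spectral sequence and, for $q=\ell$, the semistable comparison theorem.
\begin{quote}
There is a $G_{\Q_q}$-subrepresentation $N^0\subset N$ with finite image such that the Weil--Deligne representation of $N/N^0$ has only positive Frobenius weights. For $N=H^i_c(U)$, it is the compactly supported cohomology of the topological space $|U^{\rm an}|$ over a large enough finite extension of $\Q_q$.
\end{quote}
It follows that the coinvariants $H_q:=(H_\ell)_{G_{\Q_q}}\otimes\C$ form an exact functor of $H$.

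Let $\chi_q\in H^1(\Q_q,\Z_\ell)$ be the unramified character with value $1$ on Frobenius. Cup product with $\chi_q$ is injective on $N^{G_{\Q_q}}$, because a vector invariant modulo $N^0$ lies in $N^0$. Its image is $H^1_f(\Q_q,N)$, which has the same dimension \cite[\S3]{BK}. For $q=\ell$ this uses $F^0N_{\rm dR}=N_{\rm dR}$. Define the \emph{valuation} by
\[
v_q:H^1(\Q_q,H_\ell(1))\otimes\C\to H_q,\qquad
\langle\lambda,v_q(e)\rangle=\mathrm{inv}(\chi_q\cup\lambda\cup e).
\]
By local duality it is onto, with kernel $H^1_f\otimes\C$. For $H=\Q(0)$ it is $\pm\mathrm{ord}_q$. We obtain a total regulator
\[
\reg=(r_\infty,(v_q)_q):\ E(H(1))\otimes\C\to H_\infty\oplus\bigoplus_qH_q .
\]

\subsection{Selmer groups}
Let $\Sigma$ be a finite set of primes. Let $\Sel^\Sigma(H)\subset H^1(\Q,H_\ell(1))$ be the group of classes with $v_q=0$ for $q\notin\Sigma$. Let $\Sel_\Sigma(N)\subset H^1_f(\Q,N)$ be the group of classes that are locally trivial on $\Sigma$. Poitou--Tate duality and the Euler characteristic formula give
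\begin{equation}\label{GW}
\dim\Sel^\Sigma(H)=\dim\Sel_\Sigma(N)+\dim H_\infty+\sum_{q\in\Sigma}\dim H_q-\dim N^{G_\Q}.
\end{equation}

\begin{defn}
An effective motive $H$ is \emph{regular} if $H^1_f(\Q,N)=0$ and $\reg$ is injective.
\end{defn}

\begin{lem}\label{regular}
Regularity passes to summands and to effective extensions. Under $\T$, effective motives of weight $0$ are regular.
\end{lem}
\begin{proof}
The claim for summands is clear. For extensions, injectivity of $\reg$ follows from left exactness of $E$ and exactness of the local terms. If $N'\subset N$, the description of $H^1_f$ in 2.2 shows that a local class of $N'$ lies in $H^1_f$ as soon as its image in $N$ does. So $H^1_f(\Q,\cdot)$ is exact in the middle.

For $H=H_0(\operatorname{Spec}K)$, Kummer theory and $\T$ give $E(H(1))=K^*\otimes\Q$. Regularity is then Dirichlet's unit theorem together with finiteness of the class number.
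\end{proof}

\subsection{Hecke $L$-functions}
We use the following theorem of Cureton and Thorner \cite{CT} and Liu \cite{Liu}, which extends \cite{OAI}. These sources are preprints.
\begin{quote}
The $L$-function of a Hecke character of finite order, over any number field, has no zero with $\operatorname{Re}s>31/32$.
\end{quote}
For large $y$, call the set of primes $q$ with $|\log(q/y)|\le1$ the \emph{window}. By the explicit formula, the prime number theorem in the window holds with relative error $O(y^{-1/40})$ for these characters and their twists by $\Nm^{it}$. So does Chebotarev's theorem. This is uniform for bounded degree, provided the discriminant, the conductor and $|t|$ are $y^{O(1)}$.

\section{\textbf{Regulators of symbols (the local situation)}}

\subsection{Notation}
In \S\S3--6, $X$ is a smooth, geometrically connected subvariety of a projective space over $\Q$, of dimension $d\ge1$, with $X(\R)=\emptyset$. Let $\X$ be its closure over $\Z$. Fix a large and sufficiently divisible integer $a$, and put $\delta=a^d\deg X\geq7$ and $a_0=2^d\delta$.

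A \emph{tuple} $\tau=(s_0,\dots,s_d)$ consists of a form $s_0$ of degree $a_0$ and $d$ forms of degree $a$. We write $\tau^i$ for $\tau$ with $s_i$ omitted. The letter $P$ denotes $(s_1,\dots,s_d)$, and also its zero scheme. Generically this consists of $\delta$ points with geometric monodromy $S_\delta$. Let $\Res(\tau)$ be the resultant on $X$, normalized as a primitive integral polynomial.

Fix a nonzero integral polynomial $\Delta$ such that, for $q\nmid\Delta(P)$, the scheme $\X$ is smooth at $q$ and $s_1\cdots s_d$ defines a relative normal crossing divisor with smooth components. Such a prime $q$ is \emph{split} for $P$ if $P(\F_q)$ has $\delta$ elements.

If $U=X\setminus D$ is the complement of some hypersurface sections, put
\[
H(U)=H^d(U)(d)=H_d(X,D).
\]
Units $f_0,\dots,f_d$ on $U$ define, through their graph, a \emph{symbol} $\{f_0,\dots,f_d\}\in E(H(U)(1))$. Its Hodge and $\ell$-adic classes are cup products, so its total regulator is multilinear. We write $U_P$ for the complement of $s_1\cdots s_d=0$.

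A function $\mathbf a$ on a product of finite sets is \emph{balanced} if its sum over any one variable is zero. A \emph{cylinder sum} is a sum of functions each of which omits a variable. These two spaces annihilate each other. On a product of sets of forms, balanced functions are spanned by the boxes $\bigotimes_i([s_i]-[s_i'])$. Sending a box to $\{s_0/s_0',\dots,s_d/s_d'\}$ defines $\reg(\mathbf a)$.

\subsection{Finite primes}
At a closed point $x\in\X$ we regard forms as functions, up to units.

\begin{lem}\label{flags}
Let $q\neq\ell$ and $\lambda\in H(U)_q^\vee$. For the closed points $x\in\X$ above $q$ there are alternating multilinear functions $\Phi_x$ and $\Psi_x$, of $d+1$ and $d$ nonzero rational functions, almost all zero, such that
\[
\langle\lambda,v_q\{f_0,\dots,f_d\}\rangle=\sum_x\Phi_x(f_0,\dots,f_d),
\]
and with the following properties.

(i) $\Phi_x(g_0,\dots,g_d)=0$ if some $g_i$ is a unit at $x$.

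(ii) If the $g_i$ generate $\mathfrak m_x$, then $\Phi_x(g_0,\dots,g_d)=\sum_i(-1)^i\Psi_x(g_0,\dots,\hat g_i,\dots,g_d)$.

(iii) Suppose that $U\subset U_P$, that $q$ is split for $P$, and that $\Phi_x(q,P)$ is the same for all $x\in P(\F_q)$. Then $\lambda$ kills the image of $H(U_P)_q$.
\end{lem}
\begin{proof}
Since $U$ is affine, $H^{d+1}(U_{\Q_q},\Q_\ell(d+1))$ surjects onto $H^1(\Q_q,H(U)_\ell(1))$. View $\lambda$ as a functional on the former group.

Choose a regular proper alteration of $\X_{\Z_q}$ in which the complement of the preimage of $U_{\Q_q}$ has strict normal crossings \cite{dJ}. Pullback is injective on cohomology. Every closed stratum $Z$ has $H^j(Z,\Q_\ell(j))=0$ for $j>0$, by proper base change and weights. By purity, our group is therefore detected by the iterated residues at the $(d+1)$-fold points of the boundary.

Each such point gives a valuation $\val$ with values in the lexicographic group $\Z^{d+1}$, centred at a closed point of $\X$. Its residue $\partial_\val$ sends a symbol to $\det(\val(f_i))$. Write $\lambda=\sum n_\val\partial_\val$, and sum over the $\val$ centred at $x$ to define
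\[
\Phi_x=\sum n_\val\det(\val g_0,\dots,\val g_d),\qquad
\Psi_x=\sum n_\val\det(\gamma_\val,\val g_1,\dots,\val g_d),
\]
where $\gamma_\val=\min\val(\mathfrak m_x)$. Then (i) is clear. In (ii), one of the vectors $\val(g_i)-\gamma_\val$ is zero, and expanding their determinant gives the formula.

For (iii), take a class $z$ on $U_{P,\Q_q}$. Restrict it to the strict henselization at $x$, minus the divisor of $qs_1\cdots s_d$. It becomes $z_x\{q,s_1,\dots,s_d\}$ for some scalar $z_x$ if $x\in P$, and zero otherwise. So $\lambda(z)=\sum z_x\Phi_x(q,P)$. The residue theorem on the curve $q=s_1=\dots=s_{d-1}=0$ gives $\sum z_x=0$.
\end{proof}

\begin{lem}\label{ell}
We have $v_\ell\{f_0,\dots,f_d\}=0$ if $f_0$ is a prime $q\ne\ell$. The same holds if $f_i=s_i/s_i'$, where $s_i\equiv s_i'\pmod\ell$ are integral forms and the $s_i$ have no common zero on $\X_{\F_\ell}$.
\end{lem}
\begin{proof}
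In the first case $\chi_\ell\cup q=0$. In the second, work modulo $\ell^j$ over a finite extension of $\Q_\ell$. At each point of $U^{\rm an}$ some $f_i$ satisfies $|f_i-1|<1$. It is then a norm from every unramified extension of the completed residue field. Thus $\chi_\ell\cup\{f_0,\dots,f_d\}$ vanishes locally on $|U^{\rm an}|$, and lies in the first step of the Leray filtration for the map from the \'etale site to this space \cite{Ber1}.

By 2.2, an invariant class $\lambda\in H^d_c(U)$ comes from $|U^{\rm an}|$, and so lies in step $d$. The product lies in step $d+1$, which is zero because $|U^{\rm an}|$ has dimension $d$.
\end{proof}

\subsection{Monodromy}
For general $P$ put $N_P=H^d_c(U_P)=H(U_P)^\vee$. Its part of weight zero is $W_0=H^0(P)/\text{constants}$, an irreducible representation of $S_\delta$.

\begin{lem}\label{socle}
Every nonzero subspace of $N_P$ that is stable under geometric monodromy contains $W_0$. The coefficients may be any field of characteristic zero.
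\end{lem}
\begin{proof}
Let $Z$, of dimension $j\geq1$, be $X$ or an intersection of some of the divisors $D_i=\{s_i=0\}$ with $i<d$. There is an exact sequence
\[
0\to H^{j-1}_{\rm van}(Z\cap D_d)\to H^j_c(Z\setminus D_d)\to H^j_{\rm prim}(Z)\to0.
\]
The left term is nonzero as $a$ is large, and it has no invariants under loops of $s_d$. Schnell's theorem \cite{Sc} says that the tubes swept out by invariant cycles along such loops then span the primitive homology of $Z$. An invariant element of the middle term kills all tubes. So the middle term has no invariants.

Now remove the other divisors one at a time. For affine $V$ of dimension $j$, the sequence
\[
0\to H^{j-1}_c(V\cap D_i)\to H^j_c(V\setminus D_i)\to H^j_c(V)
\]
is exact. Hence $N_P$ has no invariants under loops of $s_d$.

A nonzero stable subspace therefore meets the kernel of the map from $N_P$ to $H^d_c(X\setminus\bigcup_{i<d}D_i)$. For $d=1$ this kernel is $W_0$. For $d>1$ it is the analogue of $N_P$ for the variety $D_d$, and we conclude by induction.
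\end{proof}

\subsection{The infinite place}
An \emph{array} $\Theta$ of size $R$ consists of $R$ forms in each of the $d+1$ slots, and determines $R^{d+1}$ tuples. Let $\mathcal B$ be the variety of arrays whose divisors are smooth and cross normally, and let $U_\Theta$ be the complement of these divisors. For $\Theta\in\mathcal B(\R)$ and balanced $\mathbf a$, put
\[
L_\Theta(\mathbf a)=\Bigl(r_\infty(\mathbf a),\ \Bigl(\sum_{\tau\supset\sigma}\mathbf a_\tau\log|\Res\tau|\Bigr)_\sigma\Bigr),
\]
where $\sigma$ runs over the subtuples $\tau^i$.

\begin{prop}\label{arch}
For large $R$, the map $L_\Theta$ has constant rank on a dense open subset of $\mathcal B(\R)$, on which the following hold.

(a) For every tuple $\tau$ of $\Theta$, some $\mathbf a\in\ker L_\Theta$ has $\mathbf a_\tau=1$.

(b) For every $P$ in $\Theta$ and $z\in H(U_P)^+_\R$, the vector $(z|_{U_\Theta},0)$ lies in the image of $L_\Theta$.
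\end{prop}
\begin{proof}
At a non-real point of $X$, failure of transversality imposes $2(d+1)$ real conditions on real forms. As $X(\R)=\emptyset$, the complement of $\mathcal B(\R)$ has real codimension at least two. So $\mathcal B(\R)$ is connected, and the real analytic map $L$ has a generic rank. The same is true of its restriction to $\{\mathbf a_\tau=0\}$, and by symmetry that rank does not depend on $\tau$. The source of $L$ has dimension $(R-1)^{d+1}$ and the target has dimension $O(R^d)$. Thus (a) holds generically for some $\tau$, and hence for all.

For (b), trivialize the local system $H=H(U_\Theta)$ on the universal cover of $\mathcal B(\C)$, starting at a real point. Lift the Hodge class of $\mathbf a$ to a holomorphic function $\phi_{\mathbf a}$ with values in $H_\C$, linear in $\mathbf a$. Compatibility with complex conjugation shows that $L$ continues holomorphically. Up to additive constants, the continuation is obtained by replacing $r_\infty(\mathbf a)$ with the projection $\phi_{\mathbf a}^+$ to $H^+_\C$, and $\log|\Res|$ with $\log\Res$.

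Fix $\tau$ with $\tau^0=P$, and let $\gamma$ be a meridian of the divisor $\Res\tau=0$. It acts trivially on $H$, because the intersections of at most $d$ divisors compute $H$ and remain smooth. The variation of $\phi_{\mathbf a}$ along $\gamma$ is therefore a constant $2\pi\mathrm i\,t_{\mathbf a}$. The logarithm of monodromy is a morphism of limit mixed Hodge structures \cite{SZ}, so $t_{\mathbf a}$ is a Hodge class of type $(0,0)$ in the limit. Such a class is determined by its image in $\mathrm{gr}^W_0H$, that is, by its iterated residues.

The residue of $\phi_{\mathbf a}$ at a point $x$ of a subtuple $\sigma$ is $\pm\sum_s\mathbf a_{(\sigma,s)}\log s(x)$. At the other $d$-fold points it is torsion. It follows that $t_{\mathbf a}=\mathbf a_\tau t$. Here the residue of $t$ on $P$ is $\pm[x]$, where $x$ is the point tending to the common zero of $\tau$.

So $\gamma$ changes $L(\mathbf a)$ by $2\pi\mathrm i\,\mathbf a_\tau(t^+,\mathbf 1_\tau)$, where $\mathbf 1_\tau$ is the indicator of the subtuples of $\tau$. By (a), the generic image of $L$ is spanned by the $\mathbf a$ with $\mathbf a_\tau=0$, and is therefore unchanged by $\gamma$. Hence it contains $(t^+,\mathbf 1_\tau)$. Applying this to all conjugates of $\gamma$, we find that it contains $(V^+,0)$. Here $V\subset H$ is the subrepresentation spanned by the differences of monodromy translates of $t$.

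Taking residues on $P$ shows that $W_0^\vee$ is a constituent of $V$. It occurs only once in $H$, since every other stratum is independent of some member of $P$. By Lemma \ref{socle}, every nonzero quotient of $H(U_P)$ has $W_0^\vee$ as a constituent. So $H(U_P)$ maps to zero in $H/V$. This proves (b) generically, and by continuity wherever the rank is maximal.
\end{proof}

\section{\textbf{A positivity argument (separating the places)}}

This section is combinatorial. Its result is used twice in \S6.

\subsection{Setting}
Fix integers $n\geq1$, $k\geq2$ and $R\geq2$. In this section $n$ is the number of slots. The following data depend on a parameter $y\to\infty$.

We have finite sets $T_1,\dots,T_n$ with product $T$, and subsets $T_{i,1},\dots,T_{i,R}\subset T_i$. The products $T_\theta=\prod_i T_{i,\theta_i}$ are the \emph{cells}. We have a finite set $\Xi$ with probability weights $w(x)$, labels $\xi(x)\in[-1,1]$, numbers $q_x\asymp y$, and subsets $T_i(x)\subset T_i$. Put $T(x)=\prod_i T_i(x)$.

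A \emph{configuration} is a sequence $(\tau;x_1,\dots,x_k)$ with distinct $x_j$ and $\tau\in\bigcap_j T(x_j)$. We have a measure $\nu$ on configurations, symmetric in the $x_j$, and a function $r$ on $T$ that equals $\sum_j\xi(x_j)$ on the support of $\nu$. There are two cases.

\smallskip\noindent(A) Here $n\ge2$, and the $T_{i,j}$ partition $T_i$ into asymptotically equal parts. The law of $\xi$ tends to the uniform law. Each $s\in T_i$ has a position in a fixed compact set, and $r$ is a fixed continuous function of the positions. For $j=0,1,2$ we put
\[
\w_j(\tau;x_1,\dots,x_j)=h_{k-j}\bigl(r-\xi(x_1)-\dots-\xi(x_j)\bigr)/h_k(r),
\]
where $h_k$ is the density of a sum of $k$ independent variables uniform on $[-1,1]$.

\smallskip\noindent(B) Here all $T_{i,j}=T_i$, and $\xi=r=0$ and $\w_j=1$.

\smallskip
Fourier inversion gives $h_k(t)=h_k(0)(1-b_kt^2+O(k^{-2}))$ for bounded $t$, with $b_k=O(1/k)$. So in case (A) we have $\w_j=1+O(1/k)$, and $\w_2$ differs by $O(k^{-2})$ from a polynomial of degree two in the labels.

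We make three hypotheses.

\smallskip\noindent(H1) We have $y^{n-1}\max w\to0$. For at most three distinct points $x$, the intersection of the $T_i(x)$ has density $(1+o(|\Xi|^{-1}))\prod q_x^{-1}$ in $T_i$.

\smallskip\noindent(H2) Write the $(\tau,x_1,x_2)$-marginal of $\nu$ as $w(x_1)w(x_2)f_{x_1x_2}(\tau)$ times the uniform probability on $T(x_1)\cap T(x_2)$. Then
\[
\sum_{x_1\ne x_2}w(x_1)w(x_2)\ \E\prod_{\tau}(f_{x_1x_2}-\w_2)(\tau)\longrightarrow0,
\]
where $\tau$ runs over the $2^n$ corners of a random box in $T(x_1)\cap T(x_2)$.

\smallskip\noindent(H3) $\mathcal A$ is a linear space of functions on $T$, containing the cylinder sums and their products with $r$. There are constants $c_{\theta\theta'}$ and $\e_0$ with the following property. For every choice of one element in each $T_{i,j}$, the resulting tuples $\tau_\theta$ satisfy relations
\[
A(\tau_\theta)=\sum_{\theta'\ne\theta}c'_{\theta\theta'}A(\tau_{\theta'})\quad(A\in\mathcal A),\qquad|c'_{\theta\theta'}-c_{\theta\theta'}|\le\e_0 .
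\]

A \emph{plain face} is a subtuple $s_I$ with $I$ a proper subset of the slots. A \emph{marked face} is a pair $(s_I,x)$ with $s_i\in T_i(x)$ for $i\in I$. Faces are ordered by inclusion. The \emph{type} of a face records $I$ and whether there is a mark. Put
\[
e_i(s,x)=\frac{|T_i|}{|T_i(x)|}1_{T_i(x)}(s),\quad
\mu(s_I)=\prod_{i\in I}|T_i|^{-1},\quad
\mu(s_I,x)=\mu(s_I)w(x)\prod_{i\in I}e_i(s_i,x).
\]
Then $\mu$ is a probability measure on each type, and $\|\cdot\|$ denotes its $L^2$ norm.

\begin{prop}\label{sep}
Let $\e_0$ be small in terms of $n,R,c$. In case (A), let $k$ be large in terms of these and $\sup|r|$. Suppose that $A\in\mathcal A$ and arbitrary complex functions $u_i$ satisfy
\begin{equation}\label{eq}
A(\tau)+\sum_{j=1}^k\sum_{i=1}^nu_i(\tau^i,x_j)=0
\end{equation}
outside a set of $\nu$-measure $o(1)$. Then there are functions $\alpha_i$, $\beta_i$ and $g_{ii'}=-g_{i'i}$ such that
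\begin{gather*}
u_i(\tau^i,x)=\alpha_i(\tau^i)+\beta_i(\tau^i)\xi(x)+\sum_{i'\ne i}g_{ii'}(\tau^{ii'},x),\\
A(\tau)+\sum_i\bigl(k\alpha_i(\tau^i)+\beta_i(\tau^i)r(\tau)\bigr)=0,
\end{gather*}
outside sets of marked faces and of tuples of measure $o(1)$.
\end{prop}

No bound on the $u_i$ is assumed. For this reason we must first turn (H2) into an estimate in operator norm.

\subsection{Pairs of faces}
A face of a configuration is selected by a set $I$ and possibly one of the marks $x_j$. For two such selections define a \emph{model measure} on $\tau$ and the marks in use. It is the uniform measure on $T$, times $\w_0$, $\w_1$ or $\w_2$ according to the number of marks, times $w(x)\prod_ie_i(s_i,x)$ for each mark $x$. Here $i$ runs over the slots of those selected faces that use $x$. The model gives a pair of faces $\sigma,\sigma'$ mass at most
\begin{equation}\label{model}
2\mu(\sigma)\mu(\sigma')/\mu(\sigma\wedge\sigma'),
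\end{equation}
where $\sigma\wedge\sigma'$ is the face common to the two selections.

\begin{lem}\label{pairs}
Let $f$ and $g$ be functions of the two faces, bounded by $1$. On any cell, the integrals of $fg$ for $\nu$ and for the model differ by $o(1)$, uniformly in $f$ and $g$.
\end{lem}
\begin{proof}
By (H2) and the Cauchy--Schwarz inequality for boxes, we may replace $\nu$ by the measure with density $\w_2\prod_{j=1,2}w(x_j)\prod_{i=1}^ne_i(s_i,x_j)$, for $x_1\ne x_2$. Approximate $\w_2$ uniformly by sums of products of functions of one variable. It remains to remove the superfluous factors $e_i(s_i,x)$. We may suppose that $g$ does not use the mark $x$.

Start with a slot $i$ omitted by $f$. The part $\psi$ of the integrand that depends on $s_i$, apart from the factors $e_i$, is bounded and independent of $x$. If $n=1$ it is constant, and (H1) suffices. Otherwise $\psi$ is also independent of some other slot, over which we average first. The error is then at most an average of sums
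\[
\sum_x\rho(x)\,|\langle e_i(\cdot,x)-1,\psi\rangle|,\qquad0\le\rho(x)\ll w(x)y^{n-2},
\]
where $\sum_x\rho(x)$ has bounded mean. The inner product is taken on $T_i$, or on $T_i(x')$ for the other mark $x'$.

By (H1), the functions $e_i(\cdot,x)-1$ have a Gram matrix of norm $O(y)$. Bessel's inequality bounds the sum by $O((y\sum\rho^2)^{1/2})$, which has mean $o(1)$. The remaining factors are removed in the same way, and for them the bound on $\rho$ holds without averaging. Finally, the diagonal $x_1=x_2$ has model mass $o(1)$.
\end{proof}

The lemma remains true if we delete from $\nu$ the configurations where \eqref{eq} fails. We do so.

\begin{lem}\label{prune}
Fix $\e>0$. There is a set of \emph{live} faces, closed under passing to subfaces and of measure $1-o(1)$ in each type, with the following properties. Let $\nu'$ be the restriction of $\nu$ to the configurations all of whose faces are live.

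(i) For $f$ and $g$ supported on live faces, the integrals of $fg$ over a cell for $\nu'$ and for the model differ by at most $\e\|f\|\|g\|$.

(ii) A live plain face $s_I$ has $\sum_x\mu(s_I,x)\le2\mu(s_I)$. All but a proportion $\e$ of the tuples containing it are live, meaning that all their plain faces are live.
\end{lem}
\begin{proof}
Let $\eta=o(1)$ bound the errors in Lemma \ref{pairs}. By Grothendieck's inequality \cite{Pi}, each error form is $O(\eta\|f\|_{L^2(\pi)}\|g\|_{L^2(\pi')})$ for some probability measures $\pi,\pi'$. Call a face \emph{suspect} if one of these finitely many measures exceeds $\eta^{-1/2}\mu$ there, or if it violates the first condition of (ii).

By (H1), the function $\sum_x\mu(s_I,x)/\mu(s_I)$ has mean $1$ and variance $o(1)$. So the suspect faces have measure $o(1)$. Away from them the error forms have operator norm $o(1)$.

Choose $\e_1$ much smaller than $\e$. We build a list of faces, calling a face live as long as it contains no listed face. A live face $\sigma$ is \emph{eligible} if one of the following holds:
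\begin{enumerate}
\item it is suspect;
\item the listed faces of some type containing $\sigma$ have measure $>\e_1\mu(\sigma)$;
\item for some pair of selections, the configurations whose first face is $\sigma$ and whose second face is listed have $\nu$-mass $>5\e_1\mu(\sigma)$.
\end{enumerate}
As long as possible, list an eligible face that is minimal under inclusion.

When a face is listed, none of its proper subfaces $\sigma$ satisfies (2), and its own measure is $o(\mu(\sigma))$. So at the end, for every $\sigma$, the listed faces of any type strictly containing $\sigma$ have measure at most $2\e_1\mu(\sigma)$.

In (3) the second selection is not contained in the first, since $\sigma$ is live. By \eqref{model}, the model mass of that event is therefore at most $4\e_1\mu(\sigma)$, even for the final list. Lemma \ref{pairs} now shows that the faces listed because of (3) have measure $O(\eta/\e_1)$. Descending induction on the type, using (2), shows that all listed faces have measure $o(1)$. By the variance bound, so do the faces containing them.

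No face that remains live is eligible. Condition (2) gives (ii). Condition (3) shows that $\nu-\nu'$ gives each live face $\sigma$ mass $O(\e_1\mu(\sigma))$. Cauchy--Schwarz then gives (i).
\end{proof}

\subsection{Proof of Proposition \ref{sep}}
We apply Lemma \ref{prune} with $\e$ small in terms of $k$. The constants $C$ below do not depend on $k$, $\e_0$ or $\e$.

Subtracting $\alpha_i+\beta_i\xi+\sum g_{ii'}$ from $u_i$, and adding $\sum(k\alpha_i+\beta_ir)$ to $A$, preserves \eqref{eq}. Make such a change so that $\|u\|^2=\sum\|u_i\|^2$, taken over live faces, is minimal. Then set $u_i=0$ on the other faces. Equation \eqref{eq} still holds on the support of $\nu'$, and minimality gives
\begin{gather}
\sum_x\mu(\tau^i,x)u_i(\tau^i,x)\xi(x)^j=0\qquad(j=0,1),\label{o1}\\
\E_{s_{i'}\in T_{i'}(x)}\,u_i(\tau^i,x)=\E_{s_i\in T_i(x)}\,u_{i'}(\tau^{i'},x).\label{o2}
\end{gather}
Let $A^\circ$ equal $A$ on live tuples and zero elsewhere. We must show that $u=0$ and $A^\circ=0$.

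Let $\tau\in T_\theta$ be live. Complete it at random to a choice as in (H3). With probability $1-O(\e)$ all the $\tau_{\theta'}$ are live. Put $G(\tau)=\sum_{\theta'\neq\theta}c_{\theta\theta'}\,\E A^\circ(\tau_{\theta'})$, and use the same formula when $\tau$ is not live. Averaging the relation gives
\begin{equation}\label{approx}
|A(\tau)-G(\tau)|\le C(\e_0+\sqrt\e)\sum_{\theta'\ne\theta}\bigl(\E|A^\circ(\tau_{\theta'})|^2\bigr)^{1/2}.
\end{equation}
On each cell, every term of $G$ and of the last sum is a function of one plain face, supported on live faces, of norm at most $C\|A^\circ\|$. Lemma \ref{prune}(i) and \eqref{approx} yield
\[
\int|G|^2d\nu'\geq\tfrac34\|A^\circ\|^2,\qquad\int|A-G|^2d\nu'\le\tfrac14\|A^\circ\|^2.
\]

Let $S$ be the double sum in \eqref{eq}. We evaluate $\int|S|^2$ and $\int S\bar G$ term by term in the model. By \eqref{o2}, the functions $u_i$ and $u_{i'}$ have nonnegative inner product on $T(x)$. So the terms of $|S|^2$ with a single mark contribute at least $\frac k2\|u\|^2$.

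In the terms with two marks, \eqref{o1} kills the polynomial part of $\w_2$, because each monomial has degree at most one in one of the labels. These terms contribute $k^2\cdot O(k^{-2})\|u\|^2$. Likewise \eqref{o1} and $\w_1=1+O(1/k)$ bound $\int S\bar G$ by $C\|u\|\|A^\circ\|$. In case (B) both contributions are exactly zero.

Since $S+G=G-A$ on the support of $\nu'$, we obtain
\[
(\tfrac k2-C)\|u\|^2-2C\|u\|\|A^\circ\|+\tfrac12\|A^\circ\|^2\le O(k^2\e)(\|u\|^2+\|A^\circ\|^2),
\]
with $C=0$ in case (B). The form on the left is positive definite. For small $\e$ this forces $u=0$ and $A^\circ=0$.\qed

\section{\textbf{Resultants with small prime factors}}

\subsection{The forms}
Fix an array as in Proposition \ref{arch}, and let $c_{\theta\theta'}$ be the coefficients of the relations given by part (a). Around its forms take disjoint small cubes, of equal size in each slot. We take them so small that Proposition \ref{arch} holds throughout, and that the relations can be chosen within $\e_0$ of $c$.

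Choose $b$ large in terms of $X$ and $a$, then $k$ large, and let $y\to\infty$. Put $Y=y^b$, and define $B$ by
\[
\Res(Bs_0,Ys_1,\dots,Ys_d)=y^k\Res(s_0,\dots,s_d).
\]
Let $W\le y$ be the product of the primes up to $\frac12\log y$. By Noether normalization and the divisibility of $a$, there is a tuple modulo $W$ with no zero on $\X$ modulo any prime dividing $W$.

Let $T_i$ be the set of integral forms in that residue class which lie in the cubes of slot $i$, dilated by $Y$ for $i\ge1$ and by $B$ for $i=0$. The cubes define the subsets $T_{i,j}$. We discard the forms with singular divisor on $X$. They make up a proportion $O(W/Y)$, which affects none of the estimates.

Let $\Xi$ be the union of the $\X(\F_q)$ for $q$ in the window. For $x\in\X(\F_q)$ put $q_x=q$ and $\xi(x)=\log(q/y)$, and take $w(x)$ proportional to $q^{-d-1}\log q$. Put $r=\log|\Res|-k\log y$. Its range does not depend on $k$.

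We are in case (A) with $n=d+1$. Hypothesis (H1) follows from the Lang--Weil estimate and lattice point counting, since three points impose independent conditions. It remains to construct $\nu$. In this section, exponents $C$ in bounds $Y^C$ do not depend on $b$ or $k$.

\subsection{Exceptional characters}
By Hilbert's irreducibility theorem in its quantitative form \cite[\S13]{Se}, all but a proportion $Y^{-1/3}$ of the $P\in T_1\times\dots\times T_d$ define a field $K=K_P$ of degree $\delta$ with Galois group $S_\delta$. It is totally complex, of discriminant at most $Y^C$. For a unitary Hecke character $\chi$ of $K$, put
\[
S(\chi)=\sum_\p\chi(\p)\frac{\log\Nm\p}{2\Nm\p},
\]
summed over the primes of degree one above the window.

\begin{lem}\label{sieve}
Given $C$, there is $\eta>0$ such that the following holds for all but a proportion $Y^{-1/4}$ of the $P$. Let $\chi$ have conductor and archimedean parameters at most $Y^C$. Then $S(\chi)=y^{it}\frac{\sin t}t+O(y^{-2\eta})$ if $\chi=\Nm^{it}$, and $S(\chi)=O(y^{-2\eta})$ otherwise.
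\end{lem}
\begin{proof}
For characters of finite order times $\Nm^{it}$, this is 2.4. Suppose that $J$ non-isomorphic fields $K_j$ carry characters $\chi_j$, not of this form, with $|S(\chi_j)|>y^{-2\eta}$.

As $\delta\geq7$, any two of these fields are linearly disjoint. The character $\chi_j\bar\chi_{j'}$ of the compositum is not of the form $\Nm^{it}$. Otherwise $\chi_j$ would have the same component at all complex embeddings, conjugate ones included, and would be of the excluded form.

For unramified $q$, let $\lambda_j(q)$ be the sum of $\chi_j(\p)$ over the primes of degree one above $q$. Extend $\lambda_j$ multiplicatively to squarefree products of such primes, and by zero elsewhere. For $j\neq j'$, the Dirichlet series of $\lambda_j\bar\lambda_{j'}$ is an entire Hecke $L$-function of the compositum, times an Euler product of size $y^{o(1)}$ on $\operatorname{Re}s\geq3/4$. The convexity bound gives
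\[
\sum_t\lambda_j(t)\bar\lambda_{j'}(t)e^{-t/Z}\ll Y^{C'}Z^{3/4}\le Zy^{-3},
\]
where $Z=y^{k_0}$ and $k_0$ is a large integer. For $j=j'$ the sum is at most $Zy^{o(1)}$.

Take $\eta\le1/(8k_0)$. Expand $S(\chi_j)^{k_0}$ and discard the terms with a repeated or ramified prime, which total $y^{-1+o(1)}$. We get $|\sum_t\gamma_t\lambda_j(t)|\gg y^{-1/4}$, where the coefficients $\gamma_t\le Z^{-1}y^{o(1)}$ are independent of $j$ and supported on $t\asymp Z$. Sum over $j$ and apply Cauchy--Schwarz in $t$:
\[
J^2y^{-1/2}\le y^{o(1)}(J+J^2y^{-3}).
\]
Thus $J\le y$.

Finally, a given field arises from a proportion at most $Y^{-1/3}$ of the $P$. Indeed, at each large unramified prime its splitting type excludes a positive proportion of the residue classes, and the large sieve applies \cite[\S12]{Se}.
\end{proof}

\subsection{The measure}
Call $P$ \emph{good} if it satisfies Lemma \ref{sieve} for a suitably large $C$, and its zero scheme is finite over $\Z$. Finiteness holds at the primes dividing $W$, and elsewhere fails only in codimension at least two. So by the geometric sieve \cite[Theorem 3.3]{Bh}, a proportion $1-o(1)$ of the $P$ are good.

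Let $P$ be good. Choose homogeneous coordinates $z$ for it in $\mathcal O_K$, of size at most $Y^C$, and let $\mathfrak c$ be the ideal they generate. The ideal $\mathfrak a(\tau)=s_0(z)\mathfrak c^{-a_0}$ is integral, of norm $|\Res\tau|$. Define
\[
\nu(\tau;x_1,\dots,x_k)=\frac{\kappa_P}{|T|\,h_k(r(\tau))}\prod_{j=1}^k\frac{\log q_{x_j}}2,\qquad
\kappa_P=\operatorname*{res}_{s=1}\zeta_K\cdot\prod_{\p\mid W}\Bigl(1-\frac1{\Nm\p}\Bigr),
\]
if the $x_j$ are distinct, no $q_{x_j}$ divides $\Delta(P)$, and $\mathfrak a(\tau)$ is the product of the corresponding primes $\p_j$ of $K$. In all other cases put $\nu=0$. On the support of $\nu$, the zero scheme of $\tau$ in $\X$ is the reduced scheme $\{x_1,\dots,x_k\}$.

\begin{prop}\label{smooth}
For large $k$, the measure $\nu$ satisfies {\rm(H2)}.
\end{prop}
\begin{proof}
Expand the product in (H2). Fix $x_1$, $x_2$ and the two forms in each of the slots $1,\dots,d$. These give $2^d$ corners $P$. The two forms in slot $0$ are independent. So it suffices to compute the mean over $s_0$ of $\prod_Pf_{x_1x_2}(s_0,P)$, for a subset of the corners, against a smooth function of position.

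We have $f_{x_1x_2}\le y^{o(1)}$, since $\kappa_P\ll(\log Y)^\delta$. Events whose probability is a negative power of $y$ can therefore be ignored. In particular we may assume that the corners are disjoint and \'etale, with $\Delta\neq0$, over $\Q$ and modulo $q_{x_1}q_{x_2}$. The probability that some corner is not good is still $o(1)$, and its factor is then zero. So assume that the corners in our subset are good.

Put $\mathfrak b_P=\mathfrak c^{a_0}\p_1\p_2$. The corners contain at most $a_0$ geometric points, so evaluation of $s_0$ maps onto $\bigoplus K_P$ over $\Q$. Hence there is a multiple $Q\le Y^C$ of $Wq_{x_1}q_{x_2}\prod\Delta(P)$ such that the values of the forms satisfying our congruences fill a union of classes modulo $\bigoplus Q\mathfrak b_P$ in $\bigoplus\mathfrak b_P$. The weighted number of forms above a value is asymptotically constant on cubes of side $BY^{-C}$.

Let $\Lambda(\mathfrak a)$ count the ordered factorizations of $\mathfrak a$ into $k-2$ primes of degree one above the window, prime to $Q$, each with weight $\frac12\log\Nm\p$. Then
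\[
f_{x_1x_2}(s_0,P)=(1+o(1))\,\kappa_P\,h_k(r)^{-1}\Lambda(s_0(z)\mathfrak b_P^{-1}),
\]
unless the ideal is divisible by a window prime dividing $Q$ or by the square of a window prime. These exceptions have probability $y^{-1+o(1)}$.

Let $\alpha\in\mathfrak b_P$ range over one of the small cubes, and over a class modulo $Q\mathfrak b_P$ prime to $Q$. We claim that the mean of $\kappa_P\Lambda(\alpha\mathfrak b_P^{-1})$ is
\begin{equation}\label{mean}
\bigl(h_{k-2}(r-\xi(x_1)-\xi(x_2))+o(1)\bigr)\prod_{\p\mid Q,\ \p\nmid W}\Bigl(1-\frac1{\Nm\p}\Bigr)^{-1}.
\end{equation}
To see this, bound the indicator of the cube above and below by smooth functions, and expand in Hecke characters modulo $Q$. Relative to the main term, the expansion has total mass at most $Y^C$, and archimedean parameters beyond $Y^C$ are negligible. The transform of $\Lambda/\Nm$ at $\chi$ is $(S(\chi)+O(y^{-1+o(1)}))^{k-2}$.

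By Lemma \ref{sieve}, the characters other than $\Nm^{it}$ with $|t|\le y^\eta$ contribute $O(Y^Cy^{-\eta(k-2)})$. This is $o(1)$ for large $k$. The remaining characters give a density in the logarithm of the norm. After the shift by $(k-2)\log y$, it equals $h_{k-2}+O(y^{-\eta})$. The analytic class number formula converts this to \eqref{mean}.

Multiply \eqref{mean} over the corners, and sum over classes and cubes. We obtain the corresponding mean of $\prod_P\w_2$, up to $o(1)$, times a product of local factors $\mathfrak S_q$ over the primes $q\mid Q$ with $q\nmid W$. Here $\mathfrak S_q$ is the probability that all the ideals $s_0(z)\mathfrak b_P^{-1}$ are prime to $q$, divided by $\prod_P\prod_{\p\mid q}(1-1/\Nm\p)$.

We always have $\mathfrak S_q=1+O(1/q)$. The $O(\log y)$ primes $q\mid Q$ above $\log^2y$ therefore contribute $1+o(1)$. The primes between $\frac12\log y$ and $\log^2y$ contribute a bounded factor. Such a prime has $\mathfrak S_q=1$ when the corners are disjoint and \'etale modulo $q$, which fails with probability $O(1/q)$. So the product is bounded and tends to $1$ in probability. All terms in the expansion of (H2) thus have the same limit up to sign, and they cancel.
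\end{proof}

\section{\textbf{How symbols give rise to prescribed regulators}}

Let $U$ be the complement in $X$ of the divisors of all forms in $T_0,\dots,T_d$. We say \emph{almost all} for all but a proportion $o(1)$. By 2.4, almost every $P$ is split at a proportion $1/\delta!+o(1)$ of the window.

\begin{thm}\label{symbols}
The following holds for almost all pairs $(P,q)$ with $q$ in the window and split for $P$. Every element in the image of
\[
H(U_P)_\infty\oplus H(U_P)_q\to H(U)_\infty\oplus H(U)_q
\]
is the total regulator of a complex linear combination of symbols on $U$. In particular, this combination has valuation zero at all other primes.
\end{thm}
\begin{proof}
Let $\lambda=(\lambda_\infty,(\lambda_q)_q)$ annihilate the total regulators of all symbols on $U$. We show that $\lambda$ kills the stated image for almost all $(P,q)$. This suffices, since we may choose $\lambda$ outside any finite collection of proper subspaces of the annihilator.

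\emph{The infinite place.} Take a finite set of primes containing the window and all primes at which some box in $T$ has nonzero valuation. We can omit $\ell$, by Lemma \ref{ell}. Apply Lemma \ref{flags} at each of these primes, and put $A(\tau)=-\sum_x\Phi_x(\tau)$. For balanced $\mathbf a$ we have
\begin{equation}\label{recip}
\sum_\tau\mathbf a_\tau A(\tau)=\langle\lambda_\infty,r_\infty(\mathbf a)\rangle.
\end{equation}
Let $\mathcal A$ be the space of functions on $T$ that annihilate $\ker L_\Theta$, for every array $\Theta$ with one form in each $T_{i,j}$. It satisfies (H3) by 5.1, and it contains $A$. By Lemma \ref{flags}(i) and (ii), equation \eqref{eq} holds on the support of $\nu$, with $u_i(\tau^i,x)=(-1)^i\Psi_x(\tau^i)$.

By Propositions \ref{smooth} and \ref{sep}, we have $A+\sum(k\alpha_i+\beta_ir)=0$ on almost all tuples. Almost every $P$ lies in an array consisting of such tuples. Proposition \ref{arch}(b) and \eqref{recip} then show that $\lambda_\infty$ kills $H(U_P)_\infty$.

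\emph{The prime $q$.} The other conclusion of Proposition \ref{sep} describes $\Psi_x(P)$. For split $q$ and $x\in P(\F_q)$, the elements $q,s_1,\dots,s_d$ generate $\mathfrak m_x$. By Lemma \ref{flags}(ii) there are therefore functions $g_i$ such that
\begin{equation}\label{first}
\Phi_x(q,P)=\alpha_0(P)+\beta_0(P)\xi(x)+\sum_{i=1}^dg_i(P^i,x)\qquad(x\in P(\F_q))
\end{equation}
for almost all split pairs.

We now use the symbols $\{q,s_1/s_1',\dots,s_d/s_d'\}$. Their valuations away from $q$ vanish, and their real regulator is $\log q$ times a class independent of $q$. Hence there is a function $\gamma(P)$, independent of $q$, such that $\sum_{x\mid q}\Phi_x(q,P)+\gamma(P)\log q$ is a cylinder sum $C_q(P)$. With \eqref{first}, this gives functions $\alpha$ and $\beta$ such that
\begin{equation}\label{second}
\sum_{x\in P(\F_q)}\sum_{i=1}^dg_i(P^i,x)=\alpha(P)+\beta(P)\log q+C_q(P)
\end{equation}
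for almost all split pairs.

Choose two further window primes $q'$ and $q''$, and a class of $P$ modulo $q'q''$ that is split at both. On this class the sets $P(\F_{q'})$ and $P(\F_{q''})$ are fixed. So \eqref{second} at $q'$ and $q''$ expresses $\alpha$ and $\beta$ as cylinder sums. For almost all choices of $q$, $q'$, $q''$ and the class, the left side of \eqref{second} thus agrees with a cylinder sum, for almost all $P$ in the class that are split at $q$.

Apply Proposition \ref{sep} in case (B) to the forms in this class. We take $n=d$, $k=\delta$, $R=2$ and $\Xi=\X(\F_q)$ with uniform weights. The space $\mathcal A$ consists of the cylinder sums, and the box relations give (H3). The measure $\nu$ gives each ordering of each split $P$ the uniform weight of $P$ in the class. Then $f_{x_1x_2}$ is $(\delta-2)!+o(1)$ times the indicator of splitting. Hypothesis (H1) holds as before.

For (H2), consider the geometrically irreducible variety of pairs $x_1,x_2$ together with a box of forms through them. The remaining points of each corner have monodromy $S_{\delta-2}$. By Bertini's theorem, one corner can acquire a single simple tangency while the others stay \'etale. So the joint monodromy contains a transposition in each factor separately, and is the full product. By Chebotarev's theorem over $\F_q$, the corners split asymptotically independently. This is (H2).

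The proposition shows that $\sum_ig_i(P^i,x)$ is independent of $x\in P(\F_q)$ for almost all split $P$ in the class, since the antisymmetric terms cancel. Almost every $P$ is split at a proportion of the pairs $(q',q'')$ that is bounded below. So by \eqref{first}, $\Phi_x(q,P)$ is independent of $x$ for almost all split $(P,q)$. Lemma \ref{flags}(iii) completes the proof.
\end{proof}

The divisors removed from $X$ are smooth and ample. By weak Lefschetz, $W_{-d}H(U)$ is therefore the primitive homology $V$ of $X$ in degree $d$. It lies in the image of every $H(U_P)$. This gives the special case stated in the introduction.

\section{\textbf{Comparing the two Abel-Jacobi maps}}

\subsection{Selmer classes are detected in the window}
Here $N_P$ has $\Q_\ell$-coefficients.

\begin{lem}\label{cheb}
There is $c_0>0$ with the following property. For almost all $P$, every nonzero class in $H^1_f(\Q,N_P)$ is locally nonzero at a set of split primes making up a proportion at least $c_0$ of the window.
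\end{lem}
\begin{proof}
The $N_P$ form a lisse sheaf on an open subset of an affine space. Let $N$ be its fibre, $N_\Z$ a stable lattice, and $\Pi$ its arithmetic monodromy group. For almost all $P$ the image of $G_\Q$ is all of $\Pi$ \cite[\S\S10.6, 13]{Se}.

Let $\Pi_0\subset\Pi$ be the kernel of the action on the $\delta$ points. Let $\Pi'\subset\Pi_0$ be the open set of $g$ with $1-g$ invertible on $N/W_0$. It contains a power of a Frobenius element, since $N/W_0$ has positive weights. For $(v,g)\in N_\Z\rtimes\Pi$ with $g\in\Pi'$, let $z(v,g)$ be the image of $v$ in $N/(1-g)N\simeq W_0$. This function is continuous.

We also have $H^1(\Pi,N/W_0)=0$. Indeed, by Lazard's theorem this group embeds in the $\Pi$-invariants of a subquotient of $\mathrm{Hom}(\operatorname{Lie}\Pi,N/W_0)$. Since $\Pi$ preserves the weight filtration, Frobenius has only positive weights there.

Let $\mathcal G$ be the set of closed subgroups $\Gamma\subset N_\Z\rtimes\Pi$ that surject onto $\Pi$, and on which the cocycle $(v,g)\mapsto v$ has uniform distance at least $1$ from every $N$-valued coboundary. It is compact in the Hausdorff topology.

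We claim that $z$ is not identically zero on any $\Gamma\in\mathcal G$. If $\Gamma\cap N_\Z\neq0$, then by Lemma \ref{socle} it contains a nonzero element of $W_0$, and multiplying by this element changes $z$. Otherwise $\Gamma$ is the graph of a nontrivial cocycle on $\Pi$. Up to a coboundary, this cocycle takes values in $W_0$. It restricts to a nonzero homomorphism on $\Pi_0$, which cannot vanish on the open set $\Pi'$. This proves the claim.

By compactness, there is a single open normal subgroup $O\subset N_\Z\rtimes\Pi$ such that every $\Gamma\in\mathcal G$ meets a coset of $O$ on which $z$ is defined and nowhere zero.

After scaling, a nonzero class in $H^1_f(\Q,N_P)$ is represented by a homomorphism $G_\Q\to N_\Z\rtimes\Pi$ with image in $\mathcal G$. Modulo $O$ it cuts out a field of bounded degree, unramified outside $\ell\Delta(P)$, and so of discriminant $y^{O(1)}$. A prime with Frobenius in the above coset is split, and the class is locally nonzero there. Now apply 2.4.
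\end{proof}

\subsection{Reduction to primitive homology}

\begin{lem}\label{reduce}
Every simple effective motive of weight $-d<0$ is a summand of the primitive middle homology of a variety $X$ as in 3.1.
\end{lem}
\begin{proof}
Its dual is a summand of $H^d(Y)$ with $Y$ smooth, projective and connected. Replace $Y$ by its Weil restriction from its field of constants to $\Q$. By the K\"unneth formula, we may thus assume that $Y$ is geometrically connected.

By the Lefschetz theorems, the dual is a summand of $H^j_{\rm prim}(Y')(-t)$. Here $j+2t=d$, and $Y'$ is a geometrically connected complete intersection in $Y$ of dimension $j$, or $\operatorname{Spec}\Q$ if $j=0$. If $t>0$, multiply $Y'$ by a split quadric of dimension $2t$, whose primitive middle cohomology is $\Q(-t)$. A product of primitive classes is primitive.

Finally, pass to the double cover obtained by adjoining the square root of a general negative definite form. It has no real points, and pullback is injective on primitive cohomology.
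\end{proof}

\subsection{Proof of Theorem \ref{main}}
Assume $\T$. We prove by induction on $d$ that all effective motives with weights $\geq-d$ are regular. The case $d=0$ is Lemma \ref{regular}. For $d\geq1$, Lemmas \ref{regular} and \ref{reduce} leave us with the motive $V=W_{-d}H(U)$ of \S6. Put $h=\dim H^1_f(\Q,V_\ell^\vee)$.

Take $y$ large. Choose $P$ with Galois group $S_\delta$ for which Lemma \ref{cheb} holds, and for which Theorem \ref{symbols} fails at a proportion of the window smaller than both $c_0$ and $1/(2\,\delta!)$. Let $H$ be the image of $H(U_P)$ in $H(U)$, and put $N=H_\ell^\vee\subset N_P$. Then $V\subset H$. Both $H(U)/H$ and $H/V$ have weights $>-d$, and are regular by induction. The trivial representation is not a constituent of $N_P$, so the last term of \eqref{GW} vanishes for $H$, $V$ and $H/V$.

Let $q$ be a split prime for which Theorem \ref{symbols} holds, and let $z\in H_\infty\oplus H_q$. There is $e\in E(H(U)(1))\otimes\C$ with $\reg(e)=z$. Its image for the motive $H(U)/H$ has total regulator zero, and therefore vanishes. By exactness we conclude that
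\begin{equation}\label{onto}
H_\infty\oplus H_q\ \subset\ \reg\bigl(E(H(1))\otimes\C\bigr).
\end{equation}

Let $\Sigma$ be $\emptyset$ or $\{q\}$. Push the classes in \eqref{onto} that have no valuation outside $\Sigma$ forward to $H/V$. Their regulators span $(H/V)_\infty\oplus\bigoplus_{q\in\Sigma}(H/V)_q$. By \eqref{GW} and regularity, this space has the dimension of $\Sel^\Sigma(H/V)$. By $\T$, their $\ell$-adic classes therefore span that Selmer group. So the sequence
\[
0\to\Sel^\Sigma(V)\to\Sel^\Sigma(H)\to\Sel^\Sigma(H/V)\to0
\]
is exact.

The local terms in \eqref{GW} are additive, and $H^1_f(\Q_q,V_\ell^\vee)=0$ by weights. It follows that $\dim\Sel_\Sigma(N)=h$ for both choices of $\Sigma$. In other words, $H^1_f(\Q,N)$ has dimension $h$, and all its classes are locally trivial at $q$. This group injects into $H^1_f(\Q,N_P)$, because $N_P/N$ has no invariants. As $q$ varies, Lemma \ref{cheb} forces $h=0$.

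By \eqref{GW} we now have $\dim H^1_f(\Q,V_\ell(1))=\dim V_\infty$. Apply \eqref{onto} to $z\in V_\infty$. Since $H/V$ is regular, the resulting classes lie in $E(V(1))\otimes\C$. They have no valuations, and their real regulators span $V_\infty$. By $\T$ and the dimension count, they span $H^1_f(\Q,V_\ell(1))\otimes\C$, and $r_\infty$ is bijective on this space. In particular $\reg$ is injective, so $V$ is regular. This completes the induction.

These conclusions pass to sums and summands, which proves (a) and (b). In case (c) we have $M=H(1)$ with $H(-1)$ effective, so $H_q=0$ for all $q$ by 2.2. Then $H^1_f(\Q,M_\ell)=H^1(\Q,M_\ell)$, and (c) follows from (b).\qed

\subsection{Proof of Corollary \ref{cor}}
For (i), put $M_\ell=H^i(X_{\bar F},\Q_\ell(p))$ and $n=2p-i-1>p$. By Poitou--Tate duality, the locally trivial part of $H^2(G_S,M_\ell)$ is dual to a subspace of $H^1_f(F,M_\ell^\vee(1))$. This vanishes by Theorem \ref{main}(a) and Shapiro's lemma. The local groups $H^2$ are dual to the local invariants of $M_\ell^\vee(1)$, which vanish by 2.2.

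For (ii), apply (i) over $F(\mu_{2\ell})$. A twist of the Iwasawa module then has finite coinvariants, so the module is torsion.

For (iii), the extensions attached to the cycles in question span a $\Q$-subspace $E'\subset E(M)$ with $r_\ell(E')\subset H^1_f$. By \cite[Theorem 7.1]{KLM}, their regulators span $r_\infty(E')$. By Theorem \ref{main}(b), $r_\infty$ is injective on $E'\otimes\R$.\qed

\begin{thebibliography}{KLM}
\bibitem[ABH]{ABH} L. A'Campo, H. Bekki and A. Horawa, \emph{On a rank-two case of Beilinson's conjecture}, arXiv:2612.03407.
\bibitem[Be]{Be} A. Beilinson, \emph{Higher regulators and values of $L$-functions}, J. Soviet Math. 30 (1985).
\bibitem[Ber1]{Ber1} V. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).
\bibitem[Ber2]{Ber2} V. Berkovich, \emph{An analog of Tate's conjecture over local and finitely generated fields}, Internat. Math. Res. Notices (2000), no. 13.
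\bibitem[Bh]{Bh} M. Bhargava, \emph{The geometric sieve and the density of squarefree values of invariant polynomials}, arXiv:1402.0031.
\bibitem[BK]{BK} S. Bloch and K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990.
\bibitem[Bo]{Bo} A. Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'ENS 7 (1974).
\bibitem[BST]{BST} T. Browning, E. Sofos and J. Ter\"av\"ainen, \emph{Bateman--Horn, polynomial Chowla and the Hasse principle with probability 1}, arXiv:2212.10373.
\bibitem[BLN]{BLN} F. Brunault, D. Lilienfeldt and Y. Nemoto, \emph{Elements in $K_4$ and regulator maps of Fermat curves}, arXiv:2606.24532.
\bibitem[CT]{CT} Cureton and Thorner, \emph{A quasi-Riemann hypothesis for Dedekind zeta functions}, preprint hexagon:2610.00200 (2026).
\bibitem[dJ]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).
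\bibitem[De]{De} C. Deninger, \emph{Higher regulators and Hecke $L$-series of imaginary quadratic fields I}, Invent. Math. 96 (1989).
\bibitem[DK]{DK} W. Duke and E. Kowalski, \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. 139 (2000).
\bibitem[EK]{EK} S. Evra and T. Kaufman, \emph{Bounded degree cosystolic expanders of every dimension}, Proc. STOC 2016.
\bibitem[Ga1]{Ga1} H. Garland, \emph{A finiteness theorem for $K_2$ of a number field}, Ann. of Math. 94 (1971).
\bibitem[Ga2]{Ga2} H. Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. 97 (1973).
\bibitem[Ja1]{Ja1} U. Jannsen, \emph{On the $\ell$-adic cohomology of varieties over number fields and its Galois cohomology}, Galois Groups over $\Q$, Springer, 1989.
\bibitem[Ja2]{Ja2} U. Jannsen, \emph{Mixed Motives and Algebraic $K$-Theory}, Lecture Notes in Math. 1400, Springer, 1990.
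\bibitem[Ka]{Ka} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).
\bibitem[KLM]{KLM} M. Kerr, J. D. Lewis and S. M\"uller-Stach, \emph{The Abel-Jacobi map for higher Chow groups}, Compositio Math. 142 (2006).
\bibitem[Liu]{Liu} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and quasi-Riemann hypothesis}, arXiv:2610.26835.
\bibitem[OAI]{OAI} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint (2026).
\bibitem[PR]{PR} B. Perrin-Riou, \emph{Fonctions $L$ $p$-adiques des repr\'esentations $p$-adiques}, Ast\'erisque 229 (1995).
\bibitem[Pi]{Pi} G. Pisier, \emph{Grothendieck's theorem, past and present}, Bull. Amer. Math. Soc. 49 (2012).
\bibitem[Sc]{Sc} C. Schnell, \emph{Primitive cohomology and the tube mapping}, Math. Z. 268 (2011).
\bibitem[Sch]{Sch} A. J. Scholl, \emph{Extensions of motives, higher Chow groups and special values of $L$-functions}, S\'eminaire de Th\'eorie des Nombres, Paris 1991--92, Birkh\"auser, 1993.
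\bibitem[Se]{Se} J.-P. Serre, \emph{Lectures on the Mordell--Weil Theorem}, Vieweg, 1989.
\bibitem[So]{So} C. Soul\'e, \emph{$K$-th\'eorie des anneaux d'entiers de corps de nombres et cohomologie \'etale}, Invent. Math. 55 (1979).
\bibitem[SZ]{SZ} J. Steenbrink and S. Zucker, \emph{Variation of mixed Hodge structure I}, Invent. Math. 80 (1985).
\end{thebibliography}

\end{document}
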